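# Cubic hypersurfaces over Dedekind schemes and inversion of adjunction in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Jets over a discrete valuation ring. 3. Inversion of adjunction. 4. Integral models of cubic hypersurfaces. 5. Examples. References.

## 1. Introduction

### a. Discussion of the problem

**1.1 Conventions.** $S$ is an excellent Dedekind scheme with function field $K$ and perfect residue fields at its closed points. No characteristic is excluded.

For a divisor $E$ over a normal Gorenstein scheme $Y$, we write $v_E$ for its valuation and $k_E$ for its discrepancy. For an $\mathbb R$-Cartier divisor $\Delta$ we put
$$a(E;Y,\Delta)=k_E+1-v_E(\Delta).$$
For $Z\subsetneq Y$ closed, $\operatorname{mld}_Z(Y,\Delta)$ is the infimum of these numbers over all $E$ with centre in $Z$. The scheme $Y$ is terminal (resp. canonical) if $k_E>0$ (resp. $k_E\ge0$) for all exceptional $E$.

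**1.2 Definition.** Let $X_K\subset\mathbb P^n_K$ be a smooth cubic hypersurface. A *standard model* of $X_K$ is a flat family of cubics $X$ in a projective bundle over $S$, with generic fibre $X_K$, such that:

1.2.1 $X$ is terminal;

1.2.2 every fibre is reduced and irreducible over its residue field.

For $n\ge4$ the group $\operatorname{Pic}X_K$ is generated by $\mathcal O(1)$. A standard model is then locally factorial, and it is a Mori fibre space over $S$.

**1.3 Problem.** Construct standard models, without extending $K$.

Corti [Co] solved this for cubic surfaces over complex curves. Over more general bases he conjectured that a cubic surface has a standard model or an *exceptional* one. In the exceptional case a fibre consists of three conjugate planes, and $X$ is singular along their three lines of intersection. Kollár [Ko1] proved the conjecture by minimizing invariants. Abban, Fedorchuk and Krylov [AFK] extended that method to del Pezzo surfaces of degrees 1 and 2.

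For cubic surfaces, terminality is checked by finding a Du Val section through each singular point. In higher dimension such sections need not exist (5.2). In characteristic zero one can use inversion of adjunction instead, as in [Co, 2.25], which rests on the underlying connectedness theorem. Its usual proofs need either vanishing theorems or jet schemes over a field [EMY], [IR]. In mixed characteristic, [MSTWW] treats strongly $F$-regular special fibres, but even Du Val singularities can fail that hypothesis in small characteristic.

### b. Statement and discussion of the results

**1.4 Theorem.** *Every smooth cubic hypersurface in $\mathbb P^n_K$, $n\ge4$, has a standard model over $S$. For $n=3$ there is a model which, over each local ring of $S$, is either standard, or exceptional with canonical singularities.*

So exceptional models are needed only for surfaces. In high dimension the fibres themselves have mild singularities.

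**1.5 Theorem.** *If $n\ge9$, there is a standard model all of whose geometric fibres are integral, normal and canonical.*

The bound is sharp (5.1). Both theorems rest on the following general result.

**1.6 Theorem.** *Let $\mathcal O$ be an excellent discrete valuation ring with algebraically closed residue field. Let $P$ be a regular integral separated $\mathcal O$-scheme of finite type, with closed fibre $P_0$. Let $\Delta$ be an effective $\mathbb R$-divisor on $P$, and let $\lambda\ge0$.*

1.6.1 (Inversion of adjunction.) *Let $H\not\subset\operatorname{Supp}\Delta$ be a regular prime divisor, and let $Z\subsetneq H$ be closed and contained in $P_0$. Then*
$$\operatorname{mld}_Z(P,H+\Delta)\ge\lambda\iff\operatorname{mld}_Z(H,\Delta|_H)\ge\lambda .$$

1.6.2 (Semicontinuity.) *Let $E$ be a divisor over $P$ with centre $W\subset P_0$, and let $x\in W$ be a closed point. If $\operatorname{mld}_x(P,\Delta)\ge\lambda$, then $a(E;P,\Delta)\ge\lambda-\dim W$.*

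The divisor $H$ may be vertical or horizontal, and $P$ need not be smooth over $\mathcal O$.

**1.7 Corollary.** *Let $X$ be a flat hypersurface in a smooth $\mathcal O$-scheme, with smooth generic fibre. If its special fibre is normal and canonical, then $X$ is terminal.*

The proof of 1.6 uses neither resolution of singularities nor vanishing theorems. The idea is to let the source of a jet vary: the expansion of the prime $p$ in a uniformizer becomes one more coordinate of the jet. The resulting spaces contain jets of mixed and of equal characteristic. They also carry the contracting $\mathbb G_m$-action that the Greenberg scheme of a fixed ring lacks.

### c. Open questions

**1.8** Extend 1.6 to singular $P$ and to imperfect residue fields.

**1.9** Find the analogue of 1.4 for Fano hypersurfaces of higher degree.

**1.10** Corti also asked about zero-cycles over global fields and about points of bounded height [Co, 1.24, 1.25]. These questions are not settled here.

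### d. Structure of the paper

In §2 we construct the jet spaces and relate their dimensions to discrepancies. In §3 we prove 1.6 and 1.7, and derive two rules for estimating minimal log discrepancies. In §4 we apply the rules to cubics. §5 contains examples.

### e. Acknowledgment of sources

Over a field, the correspondence between jets and valuations, and its use for inversion of adjunction, are due to Ein, Lazarsfeld, Mustață and Yasuda [EMY], [ELM]; see [IR] for positive characteristic. Sections 2 and 3 follow their plan. For a fixed source ring our construction is Greenberg's [Gr]. Varying the source resembles the variation of untilts in [FF]. The choice of model in 4.1 is Kollár's, and the analysis in 4.3 is modelled on [Co, 2.27].

## 2. Jets over a discrete valuation ring

**2.1 Notation.** In §§2–3, $\mathcal O$ and $P$ are as in 1.6, $t$ is a parameter of $\mathcal O$, and $k$ is the residue field. We allow $P=P_0$. A *point* is a closed point of $P_0$, and $d$ is the dimension of $P$ at any point.

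We use Zariski's lemma [Ko2, 2.22]. If $E$ is a divisor over an excellent integral scheme, then after finitely many blow-ups of its successive centres, the local ring at the centre is the valuation ring of $E$.

Suppose $E$ has centre in $P_0$. All its centres are then $k$-varieties. After shrinking, $E$ is a regular divisor on the top of a tower $P^r\to\dots\to P^0\subset P$, where $P^{j+1}$ is open in the blow-up of a regular subscheme $Y_j\subset P^j$ of codimension $c_j$. We have
$$k_E=\sum_j(c_j-1)\,v_E(I_{Y_j}).\tag{2.1.1}$$

**2.2 Construction.** Suppose $\operatorname{char}k=p>0$. For a perfect $k$-algebra $R$ and $h\in R^{m-1}$, put
$$\Lambda_h=W(R)[\varpi]\Big/\Big(\varpi^m,\ p-\sum_{j=1}^{m-1}[h_j]\varpi^j\Big).$$
The second relation is a nonzerodivisor modulo every power of $\varpi$, because $p$ is one in $W(R)$. Hence each element of $\Lambda_h$ has a unique expansion $\sum_{j<m}[a_j]\varpi^j$. Taking for $R$ a perfected polynomial ring, we see that the coefficients of sums and products are polynomials in $p$-power roots of the given coefficients and of the $h_j$.

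The ring $\mathcal O/t^m$ is a finite $W(k)$-algebra. An *$m$-jet* of $P$ is a pair $(h,\gamma)$, where $h\in k^{m-1}$ and
$$\gamma:\operatorname{Spec}\Lambda_h\to P\otimes\mathcal O/t^m$$
is a $W(k)$-morphism. Its *centre* is the image point.

Expanding local equations shows that the set $J_m(P)$ of $m$-jets consists of the $k$-points of the perfection of a $k$-scheme of finite type. This is functorial in $P$. Perfection does not change the topology, so the usual theorems on constructible sets and dimension apply.

If $\operatorname{char}k=0$, fix a coefficient field of the completion of $\mathcal O$. Use $k$-morphisms from $\operatorname{Spec}k[\varpi]/\varpi^m$, omit $h$, and read $[a]$ as $a$. Everything below covers both cases.

A jet has an order along any ideal $\mathfrak a$. For $e\le m$, the condition $\operatorname{ord}\mathfrak a\ge e$ is closed.

For $u\in k$, the substitution $\varpi\mapsto[u]\varpi$ defines a homomorphism $\Lambda_h\to\Lambda_{h'}$, with $h'_j=u^jh_j$. It multiplies the $j$-th coefficient of each element by $u^j$. This gives an action of the multiplicative monoid $\mathbb A^1$ on $J_m(P)$. The action preserves centres and the conditions $\operatorname{ord}\mathfrak a\ge e$, and $0$ sends each jet to the constant jet at its centre. Since $\mathbb G_m$ is connected, we obtain:

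**2.2.1** *Let $C\subset J_m(P)$ be defined by lower bounds on orders and by requiring the centre to lie in a closed set. Then each irreducible component of $C$ contains the constant jet at every point in the closure of its set of centres.*

**2.3 Lemma.** *Let $y_1,\dots,y_d$ be regular parameters at a point $x$. The coefficients of the $\gamma^*y_i$ define a bijective morphism from the set of $m$-jets centred at $x$ to $\mathbb A^{d(m-1)}$.*

*Proof.* Given coefficients $a_{ij}$, consider
$$\Lambda=\widehat{\mathcal O}_{P,x}[\varpi]\Big/\Big(\varpi^m,\ y_i-\sum_{j\ge1}[a_{ij}]\varpi^j\Big).$$
This is a local ring of length $m$, with maximal ideal $(\varpi)$ and residue field $k$. Expanding $p$ identifies it with a unique $\Lambda_h$, which gives a jet. Any jet $(h',\gamma)$ with the same coefficients induces a surjection $\Lambda\to\Lambda_{h'}$ preserving $\varpi$. By length this is an isomorphism. ∎

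Hence the truncations $J_{m+1}(P)\to J_m(P)$ are surjective, with fibres of dimension $d$.

A *cylinder* is a constructible subset $C\subset J_m(P)$, identified with its inverse images at higher levels. Its codimension
$$\operatorname{codim}C=dm-\dim C$$
is nonnegative and independent of $m$. We always take $m$ large enough.

**2.4 Lemma.** *Let $Y\subset P_0$ be closed, irreducible and regular, of codimension $c\ge1$ in $P$. Let $e\ge1$.*

2.4.1 *The cylinders $\{\operatorname{ord}I_Y\ge e\}$ and $\{\operatorname{ord}I_Y=e\}$ have codimension $ce$.*

2.4.2 *For $m>e$, the lifts of an $m$-jet with $\operatorname{ord}I_Y=e$ to the blow-up of $Y$ form a nonempty set of dimension $(c-1)e$.*

*Proof.* Choose parameters with $I_Y=(y_1,\dots,y_c)$. By 2.3, both cylinders have dimension
$$(d-c)+d(m-1)-c(e-1)=dm-ce.$$

For 2.4.2, say $\operatorname{ord}y_1=e$. Every lift lies in the chart where $y_1$ generates the exceptional ideal. So the lifts are the solutions $z_2,\dots,z_c\in\Lambda_h$ of $y_1z_i=y_i$. Each $z_i$ ranges over a coset of $\varpi^{m-e}\Lambda_h$, which has dimension $e$. ∎

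**2.5 Proposition.** *Let $\mathfrak a_1,\dots,\mathfrak a_s$ be nonzero ideals on $P$.*

2.5.1 *Let $E$ have centre $W\subset P_0$, and let $W^\circ\subset W$ be dense and open. The jets centred in $W^\circ$ with $\operatorname{ord}\mathfrak a_i\ge v_E(\mathfrak a_i)$ for all $i$ form a cylinder of codimension at most $k_E+1$.*

2.5.2 *Let $Z\subsetneq P$ be closed and contained in $P_0$. Let $C$ be a nonempty cylinder of jets centred in $Z$, on which $\operatorname{ord}\mathfrak a_i\ge m_i$. Then there are a divisor $E$ with centre in $Z$ and an integer $q\ge1$ such that*
$$q(k_E+1)\le\operatorname{codim}C,\qquad q\,v_E(\mathfrak a_i)\ge m_i\quad\text{for all } i.$$

*Proof.* For 2.5.1, take the tower of 2.1. Shrink $P^r$ so that $E$ maps into $W^\circ$, and so that all $\mathfrak a_i$ and $I_{Y_j}$ pull back to powers of $I_E$.

The jets on $P^r$ with $\operatorname{ord}I_E=1$ have codimension 1, and they map into the cylinder in question. By 2.4.2 and (2.1.1), the fibres of this map have dimension at most $k_E$. This proves 2.5.1.

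For 2.5.2, choose a closed set $Y\subset Z$ that is minimal with the following property: the part of $C$ centred in $Y$ has the same codimension as $C$. Then $Y$ is irreducible, and every dense open subset of $Y$ has the same property. Shrink $P$ so that $Y$ is regular, of codimension $c$.

By 2.4.1 there is $e\ge1$ such that $C\cap\{\operatorname{ord}I_Y=e\}$ has the same codimension as $C$. If $c\ge2$, replace this cylinder by its inverse image on the blow-up of $Y$, and repeat. By 2.4.2 the codimension drops by $(c-1)e$, so the process reaches $c=1$.

At that step put $E=Y$. Before choosing the last $e$, shrink so that the $\mathfrak a_i$ and the ideals of all earlier centres $Y_j$ become powers of $I_E$. Then put $q=e$.

The final cylinder is nonempty, and has codimension at least $q$ by 2.4.1. Evaluating orders on one of its jets gives $m_i\le q\,v_E(\mathfrak a_i)$. It also shows that the earlier values of $e$ were $e_j=q\,v_E(I_{Y_j})$. Therefore
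$$\operatorname{codim}C\ge q+\sum_j(c_j-1)e_j=q(k_E+1).\qquad∎$$

## 3. Inversion of adjunction

We begin with the easy direction, which holds for singular divisors too.

**3.1 Lemma.** *Let $D\subset P$ be a normal prime divisor not contained in $\operatorname{Supp}\Delta$. For every divisor $E$ over $D$ there is a divisor $E'$ over $P$, with the same centre, such that*
$$a(E';P,D+\Delta)=a(E;D,\Delta|_D).$$

*Proof.* Blow up $P$ along the successive centres of $E$ on the strict transforms of $D$, working near their generic points. The ambient schemes are regular there. By Zariski's lemma, the strict transform $D'$ eventually becomes regular at the centre, and the centre becomes the divisor $E$.

Locally, $D'$ is now a regular curve in a regular two-dimensional scheme. Further blow-ups of the centre separate $D'$ from the transforms of $\Delta$ and of the earlier exceptional divisors. The last exceptional divisor $E'$ meets $D'$ transversally along $E$. Near the generic point of $E$ we have
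$$K_{P'}+D'=\pi^*(K_P+D+\Delta)+\big(a(E';P,D+\Delta)-1\big)E'.$$
Restricting to $D'$ proves the lemma. ∎

**3.2 Proof of 1.6.** Write $\Delta=\sum c_iD_i$. Proposition 2.5.2 has the following consequence, valid on any of our regular schemes.

$(*)$ *If $\operatorname{mld}_Z\ge\lambda\ge0$, then every nonempty cylinder centred in $Z$ on which $\operatorname{ord}D_i\ge m_i$ has codimension at least $\lambda+\sum c_im_i$.*

Indeed, the codimension minus $\sum c_im_i$ is at least $q\,a(E)\ge\lambda$.

In 1.6.1, the implication from left to right is 3.1. For the converse, let $E$ be a divisor over $P$ with centre in $Z$. Put $\mu=v_E(H)$ and $m_i=v_E(D_i)$.

Let $C\subset J_m(P)$ be the closed set of jets centred in $Z$ with $\operatorname{ord}H\ge\mu$ and $\operatorname{ord}D_i\ge m_i$. By 2.5.1 it has a component $C'$ of dimension at least $dm-k_E-1$.

By 2.2.1, $C'$ contains a constant jet centred in $Z$, so it meets $J_m(H)$. Locally, $C'\cap J_m(H)$ is cut out in $C'$ by the remaining $m-\mu$ coefficients of an equation of $H$. Hence
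$$\dim\big(C'\cap J_m(H)\big)\ge(d-1)m-(k_E+1-\mu).$$
Applying $(*)$ on $H$ gives $k_E+1-\mu\ge\lambda+\sum c_im_i$. This is the inequality $a(E;P,H+\Delta)\ge\lambda$.

For 1.6.2, let $C$ be the closed set of jets centred in $W$ with $\operatorname{ord}D_i\ge v_E(D_i)$. Apply 2.5.1 to an open set $W^\circ$ that avoids the images of the components not dominating $W$. We find a component $C'$ that dominates $W$ and has codimension at most $k_E+1$.

By 2.2.1 the fibre of $C'$ over $x$ is nonempty. Its codimension is therefore at most $k_E+1+\dim W$. Now apply $(*)$ with $Z=\{x\}$. ∎

**3.3 Proof of 1.7.** Let $P$ be the smooth ambient scheme and $Z=\operatorname{Sing}X_0$. The hypersurface $X$ is regular outside $Z$, so it is normal.

We use inversion of adjunction over a field [IR]. For a normal hypersurface $X_0$ in a smooth variety $P_0$, in any characteristic, it gives $\operatorname{mld}_Z(P_0,X_0)=\operatorname{mld}_Z(X_0,0)$. Here this number is at least 1.

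By 1.6.1, every $E$ with centre in $Z$ satisfies $a(E;P,X)\ge1+v_E(t)\ge2$. We conclude by 3.1. ∎

For a nonzero function $f$ near a point $x$, write $\mathbf m(f)=\operatorname{mld}_x(P,\operatorname{div}f)$. For a polynomial over $k$, the point is the origin.

Positive integer weights on regular parameters $y_1,\dots,y_d$ define a filtration of $\mathcal O_{P,x}$ with graded ring $k[Y_1,\dots,Y_d]$. We write $\operatorname{in}f$ for the initial form of $f$.

**3.4 Corollary.** *Let $\lambda\ge0$.*

3.4.1 *Let $f'\ne0$ be obtained from $f$ by setting $r<d$ of the parameters equal to zero. If $\mathbf m(f')\ge\lambda$, then $\mathbf m(f)\ge\lambda+r$.*

3.4.2 *If $\mathbf m(\operatorname{in}f)\ge\lambda$, then $\mathbf m(f)\ge\lambda$.*

*Proof.* The first statement follows from 1.6.1, since $v_E(H)\ge1$ for every $E$ centred at $x\in H$.

For the second, shrink $P$ so that $x$ is the only common zero of the $y_i$. With $w_i$ the weights, put
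$$\mathcal P=\operatorname{Spec}\mathcal O_P[s,Y_1,\dots,Y_d]/(y_i-s^{w_i}Y_i).$$
The locus $s\ne0$ is $P\times\mathbb G_m$, and the subscheme $s=0$ is $\mathbb A^d_k$. Counting equations shows that $\mathcal P$ is regular of dimension $d+1$ along this subscheme.

We have $f=s^M\tilde f$, with $\tilde f|_{s=0}=\operatorname{in}f$. By 3.4.1, $\mathbf m(\tilde f)\ge\lambda+1$ at the origin.

If $E$ has centre $x$, then $E\times\mathbb G_m$ has the same log discrepancy. Its centre on $\mathcal P$ is the line $Y_1=\dots=Y_d=0$, which passes through the origin. Apply 1.6.2. ∎

These two rules reduce all the singularities in §4 to the following list.

**3.5 Lemma.** *In every characteristic, with each polynomial taken in the variables shown:*

3.5.1 $\mathbf m\ge0$ *for $uv$, and for a ternary cubic form defining a reduced curve with at worst nodes;*

3.5.2 $\mathbf m\ge1$ *for $u^2+y^2z$ and $u^2+y^3+uz^2$;*

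3.5.3 $\mathbf m\ge2$ *for $u^2+y^3+Tz^3$;*

3.5.4 $\mathbf m\ge1$ *for $u^2y+v^3+Ty^j$ and $uv(u+v)+Ty^j$, where $1\le j\le3$.*

*Proof.* The divisor $uv=0$ has normal crossings. For the cubic cone, blowing up the origin gives a crepant pair whose boundary is reduced with normal crossings. This proves 3.5.1.

In each remaining polynomial, the exponent vectors are affinely independent over every field. So any sum of some of its terms defines a smooth, possibly empty, hypersurface in the torus. On a smooth toric modification refining the Newton fan, the strict transform and the toric boundary therefore have normal crossings.

Let $E$ be centred at the origin. Let $w_i\ge1$ be the values of $v_E$ on the variables, $\Sigma$ their sum, and $M$ the least weight of a term. The normal crossing property gives $a(E)\ge\Sigma-M$, and $\Sigma-M$ is an integer. Taking positive combinations of the weights of the terms, we get:

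| polynomial | coefficients of the combination | lower bound for $\Sigma$ |
|---|---|---|
| $u^2+y^2z$ | $\frac12,\frac12$ | $M+\frac12$ |
| $u^2+y^3+uz^2$ | $\frac14,\frac13,\frac12$ | $\frac{13}{12}M$ |
| $u^2+y^3+Tz^3$ | $\frac12,\frac13,\frac13$ | $\frac76M+\frac23$ |
| $u^2y+v^3+Ty^j$ | $\frac12,\frac13,\frac16$ | $M+\frac56$ |
| $u^2v+uv^2+Ty^j$ | $\frac13,\frac13,\frac13$ | $M+\frac23$ |

Thus $\Sigma-M\ge1$ in every row. In the third row, $\Sigma-M>1$ if $M\ge3$, while $\Sigma\ge4$ if $M=2$. ∎

## 4. Integral models of cubic hypersurfaces

A given equation of $X_K$ has smooth reduction at all but finitely many points of $S$. Lattices chosen at the remaining points glue to a vector bundle on $S$. It therefore suffices to treat $S=\operatorname{Spec}\mathcal O$, with parameter $t$ and perfect residue field $k$. We assume $n\ge3$.

**4.1 Lemma** (Kollár)**.** *There is a flat cubic model $X\subset P=\mathbb P^n_{\mathcal O}$ such that, for every $k$-linear subspace $L\subset P_0$ of codimension $c$ in $P_0$,*
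$$\operatorname{mult}_LX\le\frac{3c}{n+1}.\tag{4.1.1}$$

*Proof.* The discriminant of cubic forms [De] has integer coefficients and is homogeneous of degree $D=(n+1)2^n$. It is nonzero exactly on smooth forms. A linear substitution $g$ multiplies it by $\det(g)^{3D/(n+1)}$.

Among all integral equations of $X_K$, in all linear coordinates, choose $F$ whose discriminant has least valuation. If $F\in(t,x_0,\dots,x_{c-1})^\mu$, then
$$t^{-\mu}F(tx_0,\dots,tx_{c-1},x_c,\dots,x_n)$$
is integral. This substitution changes the valuation of the discriminant by $D\big(3c/(n+1)-\mu\big)$, which must be nonnegative. ∎

From now on, $X=(F=0)$ is any model satisfying (4.1.1). We pass to the strict henselization of $\mathcal O$, which does not affect discrepancies or multiplicities. Inequality (4.1.1) remains available for Galois-stable $L$.

We write $F_0$ for the reduction of $F$. Double and triple points always refer to the total space $X$, unless stated otherwise.

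**4.2 Lemma.**

4.2.1 *$X_0$ is integral, or it is a union of three distinct conjugate hyperplanes.*

4.2.2 *$\dim\operatorname{Sing}X\le n-3$, unless $n=3$ and $X$ is exceptional.*

4.2.3 *The locus of triple points has dimension at most $n-4$.*

*Proof.* By (4.1.1), $X_0$ contains no Galois-stable hyperplane. This gives 4.2.1. A general plane section of $X_0$ is thus an integral cubic, three concurrent lines, or a triangle.

In the first two cases the section has at most one singular point. So the $(n-2)$-dimensional part of $\operatorname{Sing}X_0$ is empty or a single linear space $\Pi$. This space is Galois-stable. By (4.1.1), **$X$ is regular at the generic point of $\Pi$**.

In the triangle case, 4.2.2 can fail only if $X$ is singular along all three pairwise intersections of the hyperplanes. Then $X$ is singular along the triple intersection, and (4.1.1) gives $2\le9/(n+1)$. So $n=3$ and $X$ is exceptional.

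Triple points lie in the vertex $L$ of $X_0$, which is a Galois-stable linear space. By (4.1.1), no nonempty Galois-stable linear space consists of triple points. This proves 4.2.3 if $L$ has codimension at least 3.

Otherwise $L=\Pi$. On a lift of $\Pi$ defined over the original ring we have $F=tG$, and the reduction $G_0$ is nonzero. Triple points are singular points of $G_0=0$. An $(n-3)$-dimensional component of this singular locus would be the unique multiple hyperplane of $G_0$. That hyperplane is Galois-stable, so it does not consist of triple points. ∎

In particular $X$ is normal. In the next two lemmas we take $x=(1:0:\dots:0)$ and $f=F(1,x_1,\dots,x_n)$. The parameters at $x$ are $t,x_1,\dots,x_n$. We write $T$ for the initial form of $t$, and use 3.4 throughout.

**4.3 Lemma.** *If $x$ is a double point, then $\mathbf m(f)\ge n-1$.*

*Proof.* Let $Q$ be the quadratic initial form of $f$. There are three cases.

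**4.3.1** *$Q$ is not a square.* On a general two-dimensional subspace it restricts to $uv$. By 3.5.1, $\mathbf m(f)\ge n-1$.

In the remaining cases $Q=u^2$. After a linear change of projective coordinates and a rescaling, $u=t$ or $u=x_1$. Let $c$ be the degree 3 part of $f|_{u=0}$.

If $u=t$, then $c=F_0$, which is reduced. If $u=x_1$, the tangent cone of $X_0$ at $x$ is a double hyperplane, so $X_0$ is integral by 4.2.1. Then $c|_{T=0}=F_0|_{x_1=0}\ne0$. In both cases $c\ne0$.

**4.3.2** *$c$ is not a cube.* Give $u$ weight 3 and the other parameters weight 2. The initial form is $u^2+c$.

The restriction of $c$ to a general two-dimensional subspace has a simple root. So, setting $n-2$ variables equal to zero, we reach
$$u^2+z(y^2+\alpha yz+\beta z^2).$$
For the weights $(2,1,2)$ on $(u,y,z)$, this has initial form $u^2+y^2z$. By 3.5.2, $\mathbf m(f)\ge1+(n-2)$.

**4.3.3** *$c$ is a cube.* Then $u=x_1$. Since $c|_{T=0}\neq0$, we may arrange that $c=x_2^3$. Put $z=(x_3,\dots,x_n)$. Give $x_1$ weight 6, $x_2$ weight 4, and $t,z$ weight 3. The initial form is
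$$x_1^2+x_2^3+x_1g_2(T,z)+h_4(T,z),$$
where $g_2$ and $h_4$ are forms of degrees 2 and 4.

The polynomial $f(0,0,z)$ has degree at most 3 in $z$ and order at least 4 at $x$. So it equals $tG(z)$, where the reduction $G_0$ is a cubic form in $z$. Thus $h_4\equiv TG_0\pmod{T^2}$.

Suppose $g_2(0,z)\ne0$. Set $T=0$ and restrict $z$ to a general line. After scaling we get $x_1^2+x_2^3+x_1z^2$. By 3.5.2, $\mathbf m(f)\ge1+(n-2)$.

Suppose $g_2(0,z)=0$. The coefficient of $x_2$ in $f$, as a polynomial in $x_1,x_2$, has order at least 3 and degree at most 2 in $z$. So it too vanishes modulo $t$. Hence $X_0$ is singular along $\Pi=(x_1=x_2=0)$. Since $X$ is generically regular along $\Pi$, we have $G_0\ne0$.

Restrict $z$ to a general line, and give $(x_1,x_2,T,z)$ the weights $(6,4,6,2)$. After scaling, the initial form is $x_1^2+x_2^3+Tz^3$. By 3.5.3, $\mathbf m(f)\ge2+(n-3)$. ∎

**4.4 Lemma.** *If $x$ is a triple point, then $\mathbf m(f)\ge n-2$.*

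*Proof.* Here $F_0$ is a form in $x_1,\dots,x_n$. Restrict $f$ to a lift of a general three-dimensional subspace in these variables. We get $f'(u,v,y)\in\mathcal O[u,v,y]$, and it suffices to show $\mathbf m(f')\ge1$. The reduction $f'_0$ defines an integral plane cubic, a triangle, or three concurrent lines.

If this curve has at worst nodes, set $t=0$ and apply 3.5.1.

Otherwise it is a cuspidal cubic or three concurrent lines. In suitable coordinates,
$$f'_0=u^2y+v^3+u\,q(u,v)\qquad\text{or}\qquad f'_0=uv(u+v),$$
with $q$ quadratic.

The $y$-axis is a general line through $x$ in $\Pi$, so $X$ is regular at its general point. Hence $f'(0,0,y)=tG(y)$, where $G$ has nonzero reduction. Let $j$ be the order of this reduction at $y=0$. Then $2\le j\le3$.

Give $(u,v,y,t)$ the weights $(11,8,2,24-2j)$ in the first case and $(8,8,2,24-2j)$ in the second. All terms divisible by $tu$, $tv$ or $t^2$ have weight greater than 24, as does $uq$ in the first case. After scaling $T$, the initial forms are the two polynomials of 3.5.4. ∎

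**4.5 Proof of 1.4.** The special fibre is reduced and irreducible over the original residue field, by 4.2.1.

An exceptional divisor whose centre meets the regular locus of $X$ has positive discrepancy. So let $E$ have centre $W\subset\operatorname{Sing}X$. By 3.1 and 1.6.2, for every closed point $x\in W$,
$$k_E+1\ge\operatorname{mld}_x(P,X)-\dim W.$$

If $W$ consists of triple points, then 4.2.3 and 4.4 give
$$k_E+1\ge(n-2)-(n-4)=2.$$
Otherwise $W$ contains a double point. If $X$ is not exceptional, then 4.2.2 and 4.3 give
$$k_E+1\ge(n-1)-(n-3)=2.$$
So $X$ is terminal. If $X$ is exceptional, then $n=3$ and $\dim W\le1$, and the same estimate gives $k_E\ge0$. ∎

**4.6 Proof of 1.5.** For $n\ge9$, (4.1.1) shows that $X_0$ contains no Galois-stable linear space of codimension at most 3 in $P_0$. By the proof of 4.2, $X_0$ is integral and normal, and its vertex has dimension at most $n-4$.

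At a double point of $X_0$, repeat the proof of 4.3 on $P_0$, without the variable $T$. The last alternative in 4.3.3 is excluded by normality. We get $\operatorname{mld}_x(P_0,X_0)\ge n-2$.

At a point of the vertex, restrict to the cone over a smooth plane section. By 3.5.1 we get $\operatorname{mld}_x(P_0,X_0)\ge n-3$.

Since $\dim\operatorname{Sing}X_0\le n-3$, 3.1 and 1.6.2 show that every divisor over $X_0$ has log discrepancy at least 1. ∎

## 5. Examples

**5.1 Example.** The bound in 1.5 is sharp. Let $N$ be the norm form of the unramified cubic extension of $\mathbb Z_p$. For $3\le n\le8$, restrict
$$N(x)+pN(y)+p^2N(z)$$
to $n+1$ of its nine coordinates. Add $p^3G$, with $G$ a general integral cubic form, to make the generic fibre smooth.

Over any unramified extension of degree prime to 3, this form has valuation at most 2 on primitive vectors. So it has no zero there. But a flat model with geometrically integral special fibre has a point over some such extension, by the Lang–Weil estimate and Hensel's lemma. Hence no such model exists.

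**5.2 Example.** Models satisfying (4.1.1) need not have compound Du Val singularities. Let $c$ be a binary cubic form over $\mathbb Z_p$ that is irreducible modulo $p$, and let
$$F=c(x_0,x_1)+p\,c(x_2,x_3)+p^2c(x_4,x_5).$$
The generic fibre is smooth.

An $\mathbb F_p$-linear subspace of $X_0$ lies in $x_0=x_1=0$. The multiplicity of $X$ along it is 2 only if it also lies in $x_2=x_3=0$, and it is never 3. So (4.1.1) holds, and $X$ is terminal by 4.5.

However, $X$ has multiplicity 3 at the three geometric points
$$p=x_0=x_1=x_2=x_3=c(x_4,x_5)=0.$$
No surface section through these points is Du Val.

## References

[AFK] H. Abban, M. Fedorchuk, I. Krylov, *Stability of fibrations over one-dimensional bases*, Duke Math. J. 171 (2022).

[Co] A. Corti, *Del Pezzo surfaces over Dedekind schemes*, Ann. of Math. 144 (1996); arXiv:alg-geom/9505036.

[De] M. Demazure, *Résultant, discriminant*, Enseign. Math. 58 (2012).

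[ELM] L. Ein, R. Lazarsfeld, M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).

[EMY] L. Ein, M. Mustață, T. Yasuda, *Jet schemes, log discrepancies and inversion of adjunction*, Invent. Math. 153 (2003).

[FF] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[Gr] M. J. Greenberg, *Schemata over local rings*, Ann. of Math. 73 (1961).

[IR] S. Ishii, A. Reguera, *Singularities in arbitrary characteristic via jet schemes*, in: Hodge theory and $L^2$-analysis, Adv. Lect. Math. 39 (2017).

[Ko1] J. Kollár, *Polynomials with integral coefficients, equivalent to a given polynomial*, Electron. Res. Announc. Amer. Math. Soc. 3 (1997).

[Ko2] J. Kollár, *Singularities of the minimal model program*, Cambridge Tracts in Math. 200 (2013).

[MSTWW] L. Ma, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *An analogue of adjoint ideals and PLT singularities in mixed characteristic*, J. Algebraic Geom. 31 (2022).
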